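\documentclass[a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\g}{\mathfrak g}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Abn}{Abn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\df}{def}
\begin{document}

\title{The sharp spectral multiplier threshold on generic two-step groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the Mihlin--H\"ormander threshold of a sub-Laplacian equals half the topological dimension, on a class of two-step stratified groups that contains the generic group with any given layer dimensions $d_1,d_2$. The criterion is a codimension bound for abnormal sets. A generic group satisfies it exactly when $d_2\le2\lceil d_1/2\rceil$. Beyond this range we compute the generic threshold, except for the values of $d_2$ closest to $\binom{d_1}2$. We also prove that the threshold is not an invariant of the group. For a family of sub-Laplacians on one two-step group, we express it through the Diophantine properties of two coefficients. It is nowhere continuous and takes every value in an interval.
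\end{abstract}

\section{Introduction and main results}\label{Sec1}
Let $\cL$ be a sub-Laplacian on a stratified group $G$, that is, minus the sum of the squares of a basis of the first layer. Every bounded Borel function $F$ defines a bounded operator $F(\cL)$ on $L^2(G)$. Boundedness on the other $L^p$ spaces costs smoothness of $F$, which is measured by
\[
\|F\|_{H^s,\mathrm{sloc}}=\sup_{r>0}\|\chi_0F(r\cdot)\|_{H^s(\R)},\qquad 0\ne\chi_0\in C_c^\infty((0,\infty)).
\]
The threshold $\varsigma(\cL)$ is the infimum of the $s$ such that $\|F(\cL)\|_{p\to p}\le C_p\|F\|_{H^s,\mathrm{sloc}}$ for all $F$ and all $1<p<\infty$. For the Laplacian on $\R^d$ it equals $d/2$. If $d$ and $Q$ are the topological and homogeneous dimensions of $G$, then
\[
d/2\le\varsigma(\cL)\le Q/2.
\]
The upper bound is due to Christ and to Mauceri and Meda~\cite{Chr,MauMed}. The lower bound is due to Martini and M\"uller in step two~\cite{MMtop}, where they also proved $\varsigma(\cL)<Q/2$, and to Martini, M\"uller and Nicolussi Golo in general~\cite{MMN}.

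Hebisch, and M\"uller and Stein~\cite{Heb,MS}, discovered that the order $d/2$ suffices on Heisenberg and related groups. The equality $\varsigma(\cL)=d/2$ is now known on M\'etivier and Heisenberg--Reiter groups~\cite{Heb,Mar,MarHR} and on two-step groups with $d\le7$ or with second layer of dimension at most two~\cite{MMfree,MMnew}. Han and Yang recently proved it on the Engel group~\cite{HY}. Whether it always holds, and what $\varsigma(\cL)$ is in general, are recorded as open even in step two in \cite{MMnew,MMwave,HY}. We address these questions for generic two-step groups.

Let $V=\R^{d_1}$. Give $\so(V)$ the inner product $\frac12\tr(A^TB)$, and define $x\wedge x'\in\so(V)$ by $\ip A{x\wedge x'}=\ip{Ax}{x'}$. A subspace $W\subset\so(V)$ of dimension $d_2\ge1$, with orthogonal projection $\pi$, defines a group $G=V\times W$ by
\[
(x,u)(x',u')=(x+x',u+u'+\tfrac12[x,x']),\qquad[x,x']=\pi(x\wedge x').
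\]
The standard basis of $V$ defines a sub-Laplacian $\cL_W$. Every two-step stratified group with a sub-Laplacian arises in this way, and changing the sub-Laplacian amounts to replacing $W$ by $A^TWA$ with $A\in GL(V)$. Here $d=d_1+d_2$ and $Q=d+d_2$. A statement holds for \emph{generic} $W$ if it holds outside a proper algebraic subset of the Grassmannian.

\begin{theorem}\label{Thm1.1}
Let $1\le d_2\le\binom{d_1}2$, and let $W$ be generic.

{\rm(i)} If $d_2\le2\lceil d_1/2\rceil$, every sub-Laplacian on $G$ has threshold $d/2$. Otherwise every sub-Laplacian on $G$ has threshold at least $(d+1)/2$.

{\rm(ii)} If
\begin{equation}\label{eq1.1}
d_2\le\tbinom{d_1}2-\lfloor d_1/2\rfloor+2,
\end{equation}
then
\[
\varsigma(\cL_W)=\frac d2+\frac12\max\Bigl\{0,\ \max_k\min\bigl\{d_2-d_1-\tbinom{k-1}2,\ (k-1)(d_1-k)\bigr\}\Bigr\},
\]
where $k$ runs over the integers $k\ge2$ that occur as $\dim\ker\mu$ with $0\ne\mu\in W$.
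\end{theorem}

For example, if $d_1\ge4$ is even and $d_1\le d_2\le2d_1-2$, the generic threshold is $d_2$. Thus it exceeds $d/2$ already in dimension nine.

Theorem~\ref{Thm1.1} comes from a geometric criterion. For $\mu\in W$ let $b_1(\mu)\ge\dots\ge b_m(\mu)\ge0$, $m=\lfloor d_1/2\rfloor$, be such that the eigenvalues of $\mu$ are $\pm ib_j(\mu)$, with one further zero if $d_1$ is odd. We call $G$ \emph{regular} if
\begin{equation}\label{eq1.2}
\dist\bigl(\mu,\{\sigma\in W:\rank\sigma\le2j\}\bigr)\le Cb_{j+1}(\mu),\qquad\mu\in W,\quad0\le j<m.
\end{equation}
This clearly holds if the nonzero elements of $W$ have constant rank, as on M\'etivier and Heisenberg--Reiter groups, or if $W$ is closed under spectral truncation. It is preserved by direct products. We shall see that generic groups are regular.

A \emph{stratum} is a connected component $S$ of one of the sets $\{\sigma\in W:\rank\sigma=r\}$. Put
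\[
V_\sigma=\ker\sigma,\qquad\g_\sigma=V_\sigma\oplus[V_\sigma,V_\sigma]\subset G,\qquad\Abn(S)=\bigcup_{\sigma\in S}\g_\sigma .
\]
For $S\ne\{0\}$, the semialgebraic set $\Abn(S)$ consists of the endpoints of the abnormal curves from the identity with multiplier in $S$. Such sets are studied in the sub-Riemannian Sard problem~\cite{LMOPV,BNV}. Define
\[
e(S)=\dim S-\codim\Abn(S),\qquad e(G)=\max_Se(S).
\]
Since $e(\{0\})=0$, we have $e(G)\ge0$. Regularity and $e(G)$ do not depend on the sub-Laplacian. The sub-Laplacian enters through the defect of a stratum $S\ne\{0\}$,
\[
\df(S)=\min_{\sigma\in S}\dim Z_\sigma-1,\qquad Z_\sigma=\{\nu\in W:\nu\sigma=\sigma\nu,\ \nu V_\sigma=0\}.
\]

\begin{theorem}\label{Thm1.2}
Let $\cL$ be any sub-Laplacian on a regular two-step group $G$. If $s>(d+e(G))/2$, then
\[
\|F(\cL)\|_{L^1\to L^{1,\infty}}+\|F(\cL)\|_{p\to p}\le C_{p,s}\|F\|_{H^s,\mathrm{sloc}},\qquad1<p<\infty.
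\]
Conversely, $2\varsigma(\cL)\ge d+e(S)-\df(S)$ for every stratum $S\ne\{0\}$. Finally,
\[
\varsigma(\cL)=\frac d2\quad\Longleftrightarrow\quad\codim\Abn(S)\ge\dim S\ \text{ for every stratum }S,
\]
and $\varsigma(\cL)\ge(d+1)/2$ when this condition fails.
\end{theorem}

On a regular group, the validity of $\varsigma(\cL)=d/2$ is therefore a property of the Lie algebra. One might expect the value of $\varsigma(\cL)$ to be an algebraic invariant as well. This is false. Let $G_0=\R^5\times\R^5\times\so(5)$, with bracket $x_1\wedge x_1'+x_2\wedge x_2'$. Let $\cL^\alpha=\cL^{(1)}+\alpha\cL^{(2)}$, where $\alpha>0$ and $\cL^{(i)}$ is minus the sum of the squares of the standard basis of the $i$th copy of $\R^5$. On the regular group $G_0^3$, of dimension $60$, let $\cL_{\alpha,\alpha'}$ be the sum of $\cL^\alpha$, $\cL^{\alpha'}$ and $\cL^1$, acting on the three factors. Put
\[
M_\alpha(T)=\min_{q=1,2,\dots}\Bigl(q+\sqrt{T\dist(q\alpha,\Z)}\Bigr).
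\]

\begin{theorem}\label{Thm1.3}
For all $\alpha,\alpha'>0$,
\begin{equation}\label{eq1.3}
\varsigma(\cL_{\alpha,\alpha'})=32+\frac12\limsup_{T\to\infty}\frac{\log\bigl(M_\alpha(T)M_{\alpha'}(T)\bigr)}{\log T}.
\end{equation}
In particular, $\varsigma(\cL_{\alpha,1})$ equals $32$ for rational $\alpha$ and $32+\frac16$ for irrational $\alpha$. Every number in $[32+\frac16,32+\frac13]$ equals $\varsigma(\cL_{\alpha,\alpha'})$ for a dense set of pairs $(\alpha,\alpha')$.
\end{theorem}

Our criterion does not cover the exceptional groups that violate \eqref{eq1.2}. Some of these have threshold $d/2$ by \cite{MMnew}.

\medskip
\noindent\textbf{Open problem.} On a two-step group that is not regular, is the validity of $\varsigma(\cL)=d/2$ still independent of $\cL$?
\medskip

For the upper bound, we show that the part of a Schr\"odinger kernel with central frequency near $\mu$ stays in an explicit convex set. These sets are thickenings of the subspaces $\g_\sigma$. We estimate the volume of their union one spectral gap at a time, by a polynomial Jacobian argument taken from Katz and Rogers~\cite{KR}. Eigenvalues of $\mu$ are never differentiated, so their crossings play no role.

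For the lower bound, we follow \cite{MMtop} in applying stationary phase to Mehler's formula. That paper works at distance $1/t$ from $\mu=0$, where $t$ is the time. We work at distance $1/t$ from a stratum, whose curvature adds a phase of size $t^2$. A dimension count then shows that a stratum of least rank with $e(S)>0$ has no defect. Arithmetic enters Theorem~\ref{Thm1.3} because one central coordinate concentrates near the points $t(n_1+\alpha n_2)$, $n\in\Z^2$, and the $L^1$ norm detects how well these points are separated.

Section~\ref{Sec2} proves the localization estimate, and Section~\ref{Sec3} studies the strata. Sections~\ref{Sec4} and~\ref{Sec5} contain the upper and lower bounds. Section~\ref{Sec6} treats $G_0$, and Section~\ref{Sec7} completes the proofs of the three theorems.

\section{Fourier reduction and localization of kernels}\label{Sec2}
Throughout, $T\ge2$ is a parameter on which no constant depends. We write $A\lessapprox B$ if $A\le C_\epsilon T^\epsilon B$ for every $\epsilon>0$. A quantity is \emph{negligible} if it is $O(T^{-N})$ for every $N$.

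\subsection{Fourier reduction}
Write $F(\cL)f=f*K_F$, and let $p_z$ be the kernel of $e^{-z\cL}$. Put $f^\mu(x)=\int f(x,u)e^{-i\ip\mu u}du$. Then $K_F^\mu=F(\cL_\mu)\delta_0$, where
\[
\cL_\mu=-\sum_j\bigl(\partial_j+\tfrac i2(\mu x)_j\bigr)^2\ge b_1(\mu).
\]
With $H=i\mu$, Mehler's formula \cite[Proposition 4]{MMtop} and its Fourier transform in $x$ read
\begin{align}
p_z^\mu(x)&=(4\pi z)^{-d_1/2}\prod_j\frac{zb_j}{\sinh zb_j}\,\exp\bigl(-\tfrac14\ip{H\coth(zH)x}x\bigr),\label{eq2.1}\\
\widehat p_z(\xi,\mu)&=\prod_j\frac1{\cosh zb_j}\,\exp\bigl(-\ip{H^{-1}\tanh(zH)\xi}\xi\bigr).\label{eq2.2}
\end{align}
In particular $\|p_1^\mu\|_2\le C$. Factoring out $e^{-\cL_\mu}$ on both sides of $F(\cL_\mu)$ gives
\begin{equation}\label{eq2.3}
\|K_F^\mu\|_2+\|K_F^\mu\|_\infty\le C_R\sup|F|\qquad\text{if }F=0\text{ on }(R,\infty).
\end{equation}
The next lemma uses averaging over spectral dilations, as in \cite{HY}.

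\begin{lemma}\label{Lem2.1}
Let $F$ be smooth and supported in $[1/4,4]$. If $\Omega_0\subset r\Omega\subset W$ for all $1\le r\le2$, then $\int_{\Omega_0}\|K_F^\mu\|_2^2\,d\mu\le C|\Omega|\,\|F\|_2^2$.
\end{lemma}
\begin{proof}
We have $\|K_F^\mu\|_2^2=\int|F|^2dm_\mu$ for a spectral measure $m_\mu$, and $m_\mu([0,4])\le C$ by \eqref{eq2.3}. By scaling, $\|K_F^{r\mu}\|_2^2=r^{d_1/2}\|K_{F(r\cdot)}^\mu\|_2^2$. The integral is therefore at most $C\int_\Omega\int_{1/8}^4\int_1^2|F(r\lambda)|^2\,dr\,dm_\mu(\lambda)\,d\mu$.
\end{proof}

\subsection{Localization}
A \emph{$T$-cutoff} is a smooth function $w$ on $W$, supported in a fixed ball, with $|\partial^\gamma w|\le C_\gamma T^{|\gamma|}$ for all $\gamma$. Let $w(D)$ be the corresponding Fourier multiplier in $u$. Define the convex sets
\[
E_T(\mu)=\{(x,\pi\omega):\omega\in\so(V),\ |x|\le T,\ |\omega|\le T^2,\ |\mu x|\le1,\ |\mu\omega|\le T\}.
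\]
Fix $\chi\in C_c^\infty(\R)$, and let $k_t$ be the kernel of $\chi(\cL)e^{-it\cL}$.

\begin{proposition}\label{Prop2.2}
Let $|t|\le T$ and $\epsilon>0$, and let $w$ be a $T$-cutoff. The $L^1$ norm of $w(D)k_t$ outside $\bigcup_{\mu\in\supp w}T^\epsilon E_T(\mu)$ is negligible.
\end{proposition}
\begin{proof}
Splitting $w$ into $O(T^{d_2})$ pieces, we may assume that it is supported within $C/T$ of a point $\mu_0$ of the original support. Extend it to a cutoff of the same kind on $\so(V)$. Restricting a partial Fourier transform to $W$ corresponds to pushing forward by $(x,\omega)\mapsto(x,\pi\omega)$. Hence it suffices to treat $W=\so(V)$.

Let $X_j$ and $X_j^R$ be the left- and right-invariant horizontal fields, and put $\mathbf J=-i\nabla_\omega$. For a matrix unit $A$, let $D_A$ generate the pullback of measures by the automorphisms $(x,\omega)\mapsto(e^{sA}x,e^{sA}\omega e^{sA^T})$. Then
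\begin{equation}\label{eq2.4}
X_j+X_j^R=2\partial_j,\qquad X_j-X_j^R=i(\mathbf Jx)_j,\qquad D_A=\ip{Ax}{\nabla_x}-i\tr(A\omega\mathbf J)+c_A.
\end{equation}
A \emph{word} is a product of the operators $X_j$, $X_j^R$, $x_j/T$, $\omega_{jk}/T^2$ and $D_A/T$. We claim that $\|\mathcal Wk_t\|_2\le C_{\mathcal W}$ for every word $\mathcal W$.

Assume $t\ge0$, the other case being symmetric. Choose a real $\psi\in C_c^\infty(\R)$ with $\psi(\lambda)=\lambda$ on $\supp\chi$. Smooth compactly supported multipliers have Schwartz kernels by Hulanicki's theorem~\cite{Hul}. Thus the kernel $\upsilon$ of the unitary operator $e^{-i\psi(\cL)}$ is $\delta_0$ plus a Schwartz function, and
\[
k_t=f_0*\upsilon^{*n}*f_1,\qquad n=\lfloor t\rfloor,
\]
with $f_0,f_1$ in a bounded subset of the Schwartz space. By commutation, a word is a combination, with bounded coefficients, of words in which the invariant fields act first. These fields change only $f_0$ and $f_1$. The operators $x_j$ and $D_A$ are derivations for convolution. So is $\omega_{jk}$, up to the extra terms $\pm\frac12(x_jf*x_kf'-x_kf*x_jf')$ in $\omega_{jk}(f*f')$. All three annihilate $\delta_0$. A word with total denominator $T^l$ therefore produces $O((n+2)^l)$ convolution products. In each of them, at most $l$ factors $\upsilon$ are replaced by Schwartz functions from a finite set. The other factors $\upsilon$ act unitarily, so each product is bounded in $L^2$. This proves the claim.

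Consider sums, with bounded coefficients, of boundedly many functions $w'(\mathbf J)\mathcal Wk_t$, where $w'$ is a $T$-cutoff supported within $C/T$ of $\mu_0$. This class is stable under multiplication by the entries of
\[
x/T,\qquad\omega/T^2,\qquad\mu_0x,\qquad\omega\mu_0/T.
\]
To see this, write $\mu_0=\mathbf J+(\mu_0-\mathbf J)$. By \eqref{eq2.4}, the entries of $\mathbf Jx$ and $\omega\mathbf J/T$ are combinations of words. Moreover, $T(\mu_0-\mathbf J)_{jk}w'(\mathbf J)$ and $T^{-1}[\omega_{jk},w'(\mathbf J)]$ are again cutoffs of the same kind. It follows that
\[
\|\varrho^Nw(\mathbf J)k_t\|_2\le C_N,\qquad\varrho=1+|x|/T+|\omega|/T^2+|\mu_0x|+|\mu_0\omega|/T.
\]
Cauchy--Schwarz on $\{\varrho>T^\epsilon\}$ completes the proof.
\end{proof}

\section{Rank strata and abnormal sets}\label{Sec3}
\subsection{Regular groups}
Fix $\sigma\in W$ of rank $2j$, and let $\sigma^{-1}$ be its inverse on $V_\sigma^\perp$, extended by zero. Write $\mu$ near $\sigma$ in blocks, with index $0$ for $V_\sigma$ and index $1$ for $V_\sigma^\perp$. Then $\mu$ is congruent, by a matrix near the identity, to $\mu_{11}\oplus\Phi(\mu)$, where
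\begin{equation}\label{eq3.1}
\Phi(\mu)=\mu_{00}-\mu_{01}\mu_{11}^{-1}\mu_{10}\in\so(V_\sigma).
\end{equation}
The kernel of $d\Phi(\sigma):\nu\mapsto\nu_{00}$ in $W$ is $[V_\sigma,V_\sigma]^\perp$.

\begin{lemma}\label{Lem3.1}
If $G$ is regular, each stratum $S$ is a conic analytic submanifold of $W$, with normal space $[V_\sigma,V_\sigma]$ at $\sigma$.
\end{lemma}
\begin{proof}
We may assume $j<m$, since otherwise $S$ is open and $\dim V_\sigma\le1$. Near $\sigma$, the set of elements of rank at most $2j$ is $\Sigma=\{\Phi=0\}$, and \eqref{eq1.2} gives $\dist(\mu,\Sigma)\le C|\Phi(\mu)|$. Let $\Phi_1$ be the projection of $\Phi$ onto the range of $d\Phi(\sigma)$, and let $\Phi_2=\Phi-\Phi_1$. The set $\{\Phi_1=0\}$ is a manifold with the stated normal space. Since $d\Phi_2(\sigma)=0$, its points satisfy
\[
\dist(\mu,\Sigma)\le C|\Phi_2(\mu)|\le o(1)\dist(\mu,\Sigma)\qquad(\mu\to\sigma).
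\]
Hence it coincides with $\Sigma$ near $\sigma$.
\end{proof}

Let $\cT$ and $\cN$ be the tangent and normal spaces at $\sigma\in S$. Locally $S=\{s+\gamma(s):s\in\cT\}$, where $\gamma$ takes values in $\cN$, is homogeneous of degree one, and vanishes to second order at $\sigma\in\cT$. For $g=(x,v)\in\g_\sigma$ put
\[
B_v=\nabla^2\ip v\gamma(\sigma),\qquad\Delta_g\nu=(\sigma^{-1}\nu x,\,B_v\nu)\in\g_\sigma^\perp\quad(\nu\in\cT).
\]
Thus $B_v$ is the second fundamental form, and $B_v\sigma=0$. Differentiating $\Phi=0$ twice along $S$ gives
\begin{equation}\label{eq3.2}
\ip{B_{\pi\omega}\nu}\nu=-2\ip\omega{\nu_{10}^T\sigma^{-1}\nu_{10}},\qquad\omega\in\so(V_\sigma).
\end{equation}
Suppose that $\sigma$ moves in $S$ with velocity $\nu$ and that $g$ moves in $\g_\sigma$. Differentiating the conditions $\sigma x=0$ and $v\perp T_\sigma S$ shows that the component of the velocity of $g$ orthogonal to $\g_\sigma$ is $-\Delta_g\nu$. Let $m(S)$ be the maximal rank of $\Delta_g$ over $\sigma\in S$ and $g\in\g_\sigma$. Then $\dim\Abn(S)=\dim\g_\sigma+m(S)$, and hence
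\begin{equation}\label{eq3.3}
e(S)=m(S)-\rank\sigma.
\end{equation}
By analyticity, the maximal rank is attained on a dense open set of pairs $(\sigma,g)$. Likewise $\dim Z_\sigma$ is minimal on a dense open subset of $S$.

\begin{lemma}\label{Lem3.2}
Let $G$ be regular. If $e(G)>0$, there is a stratum with $e(S)>0$ and $\df(S)=0$.
\end{lemma}
\begin{proof}
Choose $S$ of least rank $r$ with $e(S)>0$, and suppose that $\df(S)>0$. On an open subset of $S$, choose an analytic section $\nu(\sigma)\in Z_\sigma\setminus\R\sigma$. The operator $\sigma^{-1}\nu$ on $V_\sigma^\perp$ is symmetric and not scalar. On a smaller open set its distinct eigenvalues $\kappa_1,\dots,\kappa_l$, $l\ge2$, are analytic, with eigenspaces $U_i$ of constant dimension. The element $\sigma_i=\nu-\kappa_i\sigma$ has kernel $V_\sigma\oplus U_i$. It moves in a stratum $S_i$ of rank $r-\dim U_i$, and $\g_\sigma\subset\g_{\sigma_i}$.

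Fix $\sigma$ in this set and $g\in\g_\sigma$ such that the range $R$ of $\Delta_g$ has dimension $m(S)$. Put $R_i=R\cap\g_{\sigma_i}$. A motion of $g$ in $\g_\sigma$ is also a motion in $\g_{\sigma_i}$, so
\[
m(S_i)\ge m(S)-\dim R_i.
\]
Let $(y,v)\in R_i$. Then $y\in U_i$. Also $v\in\cT$ is orthogonal to $\sigma$ and normal to $S_i$ at $\sigma_i$. Hence, for all $\dot\sigma\in\cT$,
\[
0=\ip v{d\sigma_i(\dot\sigma)}=\ip v{d\nu(\dot\sigma)}-\kappa_i\ip v{\dot\sigma}.
\]
If $\Lambda$ is the compression of $d\nu$ to $\cT$, this places $R_i$ in the $\kappa_i$-eigenspace of $\sigma^{-1}\nu\oplus\Lambda^T$. The $R_i$ are therefore independent, and $\sum_i\dim R_i\le m(S)$. By \eqref{eq3.3},
\[
\sum_ie(S_i)\ge(l-1)m(S)-(l-1)r=(l-1)e(S)>0.
\]
This contradicts the choice of $S$.
\end{proof}

\subsection{Generic groups}
\begin{proposition}\label{Prop3.3}
For generic $W$, the group $G$ is regular, and every stratum $S\ne\{0\}$ with kernel dimension $k$ satisfies
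\begin{equation}\label{eq3.4}
m(S)=m_k:=\min\{d_2-\tbinom k2-1,\ k(d_1-k)\}.
\end{equation}
If $k\ge2$ and \eqref{eq1.1} holds, then $\df(S)=0$. If $d_2>2\lceil d_1/2\rceil$, there is such a stratum with $k\in\{2,3\}$.
\end{proposition}
\begin{proof}
The nonzero elements of $\so(V)$ with kernel dimension $k$ form a manifold $\Sigma_k$ of codimension $\binom k2$. Let $I_k$ be the manifold of pairs $(\sigma,W)$ with $\sigma\in W\cap\Sigma_k$. By Sard's theorem for the semialgebraic projection $(\sigma,W)\mapsto W$, a generic $W$ is transversal to every $\Sigma_k$. Its strata in $\Sigma_k$ then have dimension $d_2-\binom k2\ge1$, and the map $\Phi$ in \eqref{eq3.1} is a submersion at each $\sigma\ne0$. We can thus set the smallest singular values of $\Phi(\mu)$ to zero by a change of $\mu$ of comparable size. This proves \eqref{eq1.2} near $\sigma$ for $2j\ge\rank\sigma$. For smaller $j$, the right side of \eqref{eq1.2} is bounded below. Compactness of the unit sphere and homogeneity give regularity.

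By \eqref{eq3.2}, $\Delta_g\nu$ depends only on $Y=\nu_{10}$, which vanishes for $\nu=\sigma$. Hence $m(S)\le m_k$. Now fix $\sigma\in\Sigma_k$ with simple nonzero eigenvalues. Choose $\omega\in\so(V_\sigma)$ and $x\in V_\sigma$ with $V_\sigma=\omega V_\sigma+\R x$. The quadratic form $\ip\omega{Y^T\sigma^{-1}Y}$ has radical $\{Y:Y\omega=0\}$. Let $\mathcal Y$ be spanned by $m_k$ vectors of an orthogonal basis for this form. An element $Y\in\mathcal Y$ orthogonal to $\mathcal Y$ lies in the radical, so it vanishes if also $Yx=0$. Take $W=\cT\oplus\so(V_\sigma)$, where $\cT\subset T_\sigma\Sigma_k$ contains $\sigma$, has dimension $d_2-\binom k2$, and is mapped onto $\mathcal Y$ by $\nu\mapsto\nu_{10}$. For this $W$ the map $\Delta_{(x,\pi\omega)}$ has rank $m_k$. The same then holds on a Zariski-open set of subspaces $W\ni\sigma$.

Furthermore, $Z_\sigma$ is the intersection of $W$ with a fixed space of dimension $(d_1-k)/2$. For $k\ge2$ this dimension is at most $\lfloor d_1/2\rfloor-1$. Under \eqref{eq1.1} we obtain $Z_\sigma=\R\sigma$ for generic $W\ni\sigma$. The pairs violating one of these conclusions form a semialgebraic subset of $I_k$ of smaller dimension. Its generic fiber has dimension less than $d_2-\binom k2$, so it contains no stratum. This proves \eqref{eq3.4} and the assertion on $\df(S)$.

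Let $d_2>2\lceil d_1/2\rceil$. Since $\Phi$ is a submersion, it suffices to find $0\ne\sigma\in W$ with $\dim V_\sigma\ge2$. For even $d_1$, solve $\sigma x=0$ for a fixed $x\ne0$. For odd $d_1$ we use the classical Stiefel--Whitney argument for spaces of constant rank. Suppose that all the kernels are lines. They form a line bundle $\mathcal K$ on $\mathbb P(W)$. If $\mathcal O$ is the tautological bundle, the natural map $\mathcal O\otimes V\to V$ has kernel $\mathcal O\otimes\mathcal K$ and cokernel $\mathcal K$. With $a=w_1(\mathcal O)$ and $w_1(\mathcal K)\in\{0,a\}$, this yields $(1+a)^{d_1-1}=1$ or $(1+a)^{d_1+1}=1$ in $\mathbb F_2[a]/(a^{d_2})$. Hence $d_2\le d_1+1$, a contradiction.
\end{proof}

\section{Volume estimates and $L^1$ kernel bounds}\label{Sec4}
We use the standard uniform finiteness and selection properties of semialgebraic families~\cite{BCR}. The proof of the next lemma adapts the Jacobian argument of \cite{KR}.

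\begin{lemma}\label{Lem4.1}
Let $X,X',A\subset\R^Q$ be semialgebraic sets of bounded complexity, with $\dim A\le D\le Q$, and let $0<\lambda\le1$. Suppose that for every $y\in X$ there is $a\in A$ such that $a+s(y-a)/\lambda\in X'$ for $0\le s\le1$. Then $|X|\le C\lambda^{Q-D}|X'|$.
\end{lemma}
\begin{proof}
Choose $a=a(y)$ semialgebraically, with bounded complexity. Outside a null set, $X$ is open, $a$ is $C^1$, and $\rank da\le D$. Put $\Gamma_s(y)=a+s(y-a)/\lambda$. For fixed $y$, the polynomial $s\mapsto\det d\Gamma_s(y)$ has degree at most $Q$, is divisible by $s^{Q-D}$, and equals $1$ at $s=\lambda$. Therefore
\[
1\le C\lambda^{Q-D}\int_0^1|\det d\Gamma_s(y)|\,ds.
\]
The fibers of $\Gamma_s$ have boundedly many isolated points. The area formula gives $\int_X|\det d\Gamma_s|\le C|X'|$, and the lemma follows.
\end{proof}

\begin{proposition}\label{Prop4.2}
Let $G$ be regular, $D=d+e(G)$ and $s>D/2$. Then $\|K_F\|_1\le C\|F\|_{H^s}$ whenever $\supp F\subset[1/2,2]$.
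\end{proposition}
\begin{proof}
Let $\chi\in C_c^\infty((1/4,4))$ equal one on $[1/2,2]$. By a Littlewood--Paley decomposition, it suffices to prove
\begin{equation}\label{eq4.1}
\|K_{\chi F}\|_1\lessapprox T^{D/2}\|F\|_2
\end{equation}
when $T$ is a power of two and $\supp\widehat F\subset[-T,T]$. Only bounded $\mu$ contribute to this kernel.

\emph{Step 1: Decomposition.} Given $\mu$, put $\beta_0=1$ and $\beta_{m+1}=1/T$. For $1\le j\le m$, let $\beta_j$ be the largest power of two not exceeding $\min\{1,b_j(\mu)+1/T\}$. Call $j\in\{0,\dots,m\}$ a \emph{gap} if $\beta_{j+1}\le c_0\beta_j$, where $c_0$ is a small constant. At each gap there are a stratum $S_j$ of rank $2j$ and a point $\sigma\in S_j$ such that
\begin{equation}\label{eq4.2}
|\mu-\sigma|\le C\beta_{j+1},\qquad|\sigma^{-1}|\le C/\beta_j.
\end{equation}
Indeed, the first bound is \eqref{eq1.2}, or we take $\sigma=\mu$ if $j=m$. For $j\ge1$ it implies $b_j(\sigma)\ge\beta_j/4$, because $b_j(\mu)\ge\beta_j/2$. For $j=0$ we have $\sigma=0$.

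The \emph{type} of $\mu$ is the list of the $\beta_j$ and of the chosen strata $S_j$. There are $O((\log T)^m)$ types. Take a partition of unity by $T$-cutoffs with supports of diameter $O(1/T)$, and group them by the type of one point in each support. It suffices to estimate $w(D)K_{\chi F}$, where $w$ is the sum of one group.

For this type, let $\Omega$ be the set of all $\mu$ with $|\mu|\le C$ that satisfy \eqref{eq4.2} at every gap for some $\sigma\in S_j$. It is semialgebraic of bounded complexity. The strata are cones, so after enlarging $C$ we have $\supp w\subset r\Omega$ for $1\le r\le2$. Let $\Omega(h)$ be the $h$-neighborhood of $\Omega$, and put
\[
U(h)=\bigcup_{\mu\in\Omega}\{(x,\pi\omega):|x|,|\omega|\le1,\ |\mu x|,|\mu\omega|\le h\},\qquad X(h)=\Omega(h)\times U(h)\subset\R^Q.
\]
The union of the $E_T(\mu)$ over $\Omega$ has volume $T^Q|U(1/T)|$. The kernel $K_{\chi F}$ is an integral of the $k_t$, $|t|\le T$, with total weight $O(T^{1/2}\|F\|_2)$. Proposition~\ref{Prop2.2}, Lemma~\ref{Lem2.1} and Cauchy--Schwarz give
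\begin{equation}\label{eq4.3}
\|w(D)K_{\chi F}\|_1^2\lessapprox\bigl(1+T^Q|X(1/T)|\bigr)\|F\|_2^2.
\end{equation}

\emph{Step 2: Crossing a gap.} Put $\lambda=\beta_{j+1}/\beta_j$. We claim that
\begin{equation}\label{eq4.4}
|X(\beta_{j+1})|\le C\lambda^{Q-D}|X(\beta_j)|.
\end{equation}
If $j$ is not a gap, this follows from monotonicity. At a gap, we apply Lemma~\ref{Lem4.1} with $A=S_j\times\Abn(S_j)$ and $X'=\Omega(C\beta_j)\times CU(\beta_j)$. Note that $\dim A\le D$ and $|X'|\le C|X(\beta_j)|$. We check the hypothesis separately in the two factors.

A point of $\Omega(\beta_{j+1})$ is within $C\lambda\beta_j$ of $S_j$, which settles the first factor. Let $(x,\pi\omega)\in U(\beta_{j+1})$ come from $\mu\in\Omega$. Take $\sigma$ as in \eqref{eq4.2}, and let $P$ be the orthogonal projection onto $V_\sigma$. Then $|\sigma x|+|\sigma\omega|\le C\lambda\beta_j$. Since $\omega$ is skew, it follows that $|x-Px|+|\omega-P\omega P|\le C\lambda$. The points
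\[
x_s=Px+s(x-Px)/\lambda,\qquad\omega_s=P\omega P+s(\omega-P\omega P)/\lambda,\qquad0\le s\le1,
\]
are thus bounded and satisfy $|\sigma x_s|+|\sigma\omega_s|\le C\beta_j$. The same bound holds with $\mu$ in place of $\sigma$. Hence $(x_s,\pi\omega_s)\in CU(\beta_j)$, while $(x_0,\pi\omega_0)\in\Abn(S_j)$. This proves \eqref{eq4.4}.

Multiplying over $j$ gives $|X(1/T)|\le CT^{D-Q}$. Now \eqref{eq4.1} follows from \eqref{eq4.3}.
\end{proof}

\section{Stationary phase along a stratum}\label{Sec5}
\subsection{Two auxiliary estimates}
We obtain lower bounds by testing the kernels $p_{1+it}$ for $t\in I_T=[T/2,2T]$.

\begin{lemma}\label{Lem5.1}
Let $s>\varsigma(\cL)$. Let $\phi_t$, $t\in I_T$, be a measurable family with $\|\phi_t\|_2\le T^C$. Suppose that $\|\int_{I_T}e^{itE}\phi_t\,dt\|_\infty\le B$ for all $E\in\R$, where $B\ge T^{-C}$. Then
\[
\Bigl|\frac1T\int_{I_T}\ip{p_{1+it}}{\phi_t}\,dt\Bigr|\lessapprox T^{s-1/2}B.
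\]
\end{lemma}
\begin{proof}
Let $\chi\in C_c^\infty(\R)$ equal one on $[1/2,2]$, and put
\[
\Phi_E=\int_{I_T}e^{itE}\phi_t\,dt,\qquad f_E=\int\chi(t/T)e^{itE}p_{1+it}\,dt=F_E(\cL)p_{1/2},
\]
where $F_E(\lambda)=Te^{-\lambda/2}\widehat\chi(T(\lambda-E))$. Since $s>d/2>1/2$, we have $\|F_E\|_{H^s,\mathrm{sloc}}\le CT^{s+1/2}(1+|E|)^{-2}$. The norm $\|f_E\|_p$ obeys the same bound for each $1<p<\infty$. Given $\epsilon>0$, interpolation between $L^2$ and $L^\infty$ gives $\|\Phi_E\|_{p'}\le CT^\epsilon B$ for $p$ close to $1$. Now use H\"older's inequality in Parseval's identity $2\pi\int\ip{p_{1+it}}{\phi_t}dt=\int\ip{f_E}{\Phi_E}dE$.
\end{proof}

\begin{lemma}\label{Lem5.2}
Let $f(y,v)$ and $\Psi(y)$ be real and smooth near $(y_0,v_0)$. Suppose that $\nabla_y^2f$ has constant rank $\rho$, and that the form $\nabla^2\Psi(y_0)$ restricted to $\ker\nabla_y^2f(y_0,v_0)$ has rank at least $\rho'$. There are neighborhoods of $y_0$ and $v_0$ such that, for smooth $\varphi$ supported in the first,
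\[
\Bigl|\int\varphi(y)e^{i(T^2f(y,v)-T\Psi(y)+\ell\cdot y)}dy\Bigr|\le C_\varphi T^{-\rho-\rho'/2},
\]
uniformly for $v$ in the second and for all $\ell$.
\end{lemma}
\begin{proof}
Take $y_0=0$ and linear coordinates $y=(y',y'')$ in which the kernel is $\{y'=0\}$. Write $\ell'=T^2q$. Integration by parts in $y'$ reduces us to $q$ near $q_0=-\nabla_{y'}f(0,v_0)$. Apply stationary phase with parameters \cite[Section 7.7]{Hor} in $y'$, with large parameter $T^2$ and phase $f+q\cdot y'-h\Psi$, $h=1/T$. We obtain $T^{-\rho}$ times an amplitude with bounded derivatives. The critical value is
\[
f_*(y'',v,q)-h\Psi(y_c',y'')+O(h^2),
\]
where $y_c'$ and $f_*$ are the critical point and value for $h=0$.

The matrix $\nabla_{y''}^2f_*$ is a Schur complement of $\nabla_y^2f$, and it vanishes by the rank assumption. Thus $f_*$ and $y_c'=\nabla_qf_*$ are affine in $y''$. At $(v_0,q_0)$ the function $y_c'$ vanishes to second order at $0$, so it vanishes identically. Consequently the Hessian of $\Psi(y_c',y'')$ is nondegenerate on a fixed $\rho'$-dimensional subspace for all nearby parameters. Stationary phase along this subspace gives the factor $T^{-\rho'/2}$, uniformly in the linear terms.
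\end{proof}

\subsection{The lower bound}
We need the following result of Martini and M\"uller \cite[Proposition 6]{MMtop}. For every nonzero subspace $W'\subset\so(V')$ there are $x\in V'$ and $\eta\in W'$, of operator norm less than one, at which the Hessian of the function $\eta\mapsto\ip{H\cot(H)x}x$, $H=i\eta$, on $W'$ is nondegenerate.

\begin{proposition}\label{Prop5.3}
If $G$ is regular and $S\ne\{0\}$ is a stratum, then $2\varsigma(\cL)\ge d+e(S)-\df(S)$.
\end{proposition}
\begin{proof}
Let $\rho$ be the maximal rank of $B_v$ over all normal vectors of $S$. Choose $\sigma\in S$ at which the number of distinct eigenvalues is maximal, $\dim Z_\sigma$ is minimal, and $B_v$ and $\Delta_g$ attain the ranks $\rho$ and $m(S)$. Each condition holds on a dense open set. We use the notation $\cT,\cN,\gamma$ of Section~\ref{Sec3}, and write $P_s$ for the orthogonal projection onto $\ker(s+\gamma(s))$.

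\emph{Step 1: Expansion of the kernel.} Near $s=\sigma$, the distinct positive eigenvalues $\lambda_1(s)<\dots<\lambda_l(s)$ of $i(s+\gamma(s))$ are analytic, with constant multiplicities $r_j$. For $n\in\mathbb N_0^l$ put $\tau_n=\sum_j(2n_j+r_j)\lambda_j$. For $\eta\in\cN$ put
\[
\psi(\xi,s,\eta)=\ip{H^{-1}\tan(H)P_s\xi}{P_s\xi},\qquad H=iP_s\eta P_s,\quad\|H\|<1.
\]
Locally uniformly as $t\to\infty$,
\begin{equation}\label{eq5.1}
\widehat p_{1+it}\bigl(\xi,s+\gamma(s)+\eta/t\bigr)=e^{-it\psi}\Bigl(\sum_na_n(\xi,s,\eta)e^{-it\tau_n(s)}+O(1/t)\Bigr),
\end{equation}
with analytic coefficients and an absolutely convergent series. To see this, split $i\mu$ in \eqref{eq2.2} into its spectral blocks near $0$ and $\pm\lambda_j$. The block near $0$ is $H/t+O(t^{-2})$. It contributes $e^{-it\psi}$ times a nonvanishing function analytic in $(\xi,s,\eta,1/t)$. On the block near $\lambda_j$,
\[
(1+it)i\mu=it\lambda_j+\lambda_j+iH_j(s,\eta)+O(1/t),
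\]
with $H_j$ Hermitian and $H_j(s,0)=0$. Since $\lambda_j>0$, the contribution of the blocks near $\pm\lambda_j$ is, up to $O(1/t)$, equal to $e^{-itr_j\lambda_j}$ times a power series in $e^{-2it\lambda_j}$ with radius of convergence greater than one. This gives \eqref{eq5.1}.

At $\eta=0$, the coefficient $a_n$ is a Gaussian in $\xi$, independent of $n$, times a nonzero multiple of $\prod_jL_{n_j}^{(r_j-1)}(2|\xi_j|^2/\lambda_j)$. Here $L_{n_j}^{(r_j-1)}$ is a Laguerre polynomial and $\xi_j$ is the spectral component of $\xi$ for $\pm\lambda_j$. The $a_n$ are thus linearly independent. Fix $n$ such that $n_j/r_j$ is strictly increasing, and put $\tau=\tau_n$. The finite sum $a$ of all $a_{n'}$ with $\tau_{n'}\equiv\tau$ is a nonzero analytic function.

\emph{Step 2: The rank of the phase.} The partial Legendre transform of $\psi(\cdot,\sigma,\eta)$ on $V_\sigma$ is $\frac14\ip{H\cot(H)x}x$, and $\eta\mapsto H$ is injective on $\cN$. By the quoted result, which is not needed if $\cN=0$, the Hessian of $\psi(\cdot,\sigma,\cdot)$ on $V_\sigma\times\cN$ is nondegenerate at some $(\xi_0,\eta_0)$. Its gradient map is open there. After a small change of the point, its gradient $g=(x_0,v_0)\in\g_\sigma$ satisfies $\rank B_{v_0}=\rho$ and $\rank\Delta_g=m(S)$. Put
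\[
\cT_0=\ker B_{v_0},\qquad\cT_1=\ker\Delta_g=\{\nu\in\cT_0:\nu x_0=0\}.
\]
Replacing $\xi_0$ by $\delta\xi_0$ changes $g$ to $(\delta x_0,\delta^2v_0)$ and preserves these spaces. Define
\[
\Psi(\xi,s,\eta,r)=r\tau(s)+r\psi(\xi,s,r\eta),\qquad y_0=(\delta\xi_0,\sigma,\eta_0,1).
\]
Let $\rho'$ be the rank of $\nabla^2\Psi(y_0)$ on $V\times\cT_0\times\cN\times\R$. We claim that, for small $\delta>0$,
\begin{equation}\label{eq5.2}
2\rho+\rho'\ge d+e(S)-\df(S)+1.
\end{equation}

The vector $\nabla_\xi\Psi$ always lies in the range of $P_s$. The Hessian therefore pairs $\xi'\in V_\sigma^\perp$ with $(\dot\xi,\nu,\dot\eta,\dot r)$ to $-\delta\ip{\xi'}{\sigma^{-1}\nu x_0}$. By the rank formula for bordered matrices, $\rho'$ is $2(m(S)-\rho)$ plus the rank of the Hessian on $V_\sigma\times\cT_1\times\cN\times\R$. After rescaling $\xi$ by $\delta$, this last form is $\mathcal Q_0+\delta^2\mathcal Q_1$. Here $\mathcal Q_0$ is the Hessian of $r\tau(s)$ on $\cT_1\times\R$, and $\mathcal Q_1$ is nondegenerate on $V_\sigma\times\cN$. For small $\delta$ its rank is at least $\rank\mathcal Q_0+\dim\g_\sigma$.

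For $\nu\in\cT_0$ we have $\gamma''(\sigma)(\nu,\nu)=0$. Otherwise $\ip{B_v\nu}\nu\ne0$ for some $v$, and $B_{v_0+\epsilon v}$ would have rank greater than $\rho$. We may thus compute $\tau''(\nu,\nu)$ along the line $\sigma+\epsilon\nu$, interpreting $r_j\lambda_j$ as the sum of the eigenvalues in the $j$th cluster. Put $\lambda_{-j}=-\lambda_j$, $c_{\pm j}=\pm(1+2n_j/r_j)$ and $\lambda_0=c_0=0$, and let $\Pi_j$ be the spectral projections of $i\sigma$. Second-order perturbation theory gives
\[
\tau''(\nu,\nu)=\sum_{-l\le j<k\le l}\frac{c_k-c_j}{\lambda_k-\lambda_j}\,\|\Pi_j\nu\Pi_k\|_{\mathrm{HS}}^2 .
\]
All the coefficients are positive, and $\Pi_0\nu\Pi_0=0$ on $\cT$. The kernel of this form on $\cT_1$ therefore lies in $Z_\sigma$. It contains $\sigma$, and $\tau'(\sigma)\sigma=\tau(\sigma)\ne0$. Hence $\rank\mathcal Q_0\ge\dim\cT_1-\dim Z_\sigma+2$. Since $\dim\cT_1=\dim S-m(S)$, we obtain
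\[
2\rho+\rho'\ge\dim S+\dim\g_\sigma+m(S)-\df(S)+1,
\]
which is \eqref{eq5.2}. We fix such a $\delta$.

\emph{Step 3: Testing.} Let $\varphi$ be $a(\xi,s,r\eta)$ times a nonnegative bump function supported near $y_0$. With $r=t/T$ and $\mu=s+\gamma(s)+\eta/T$, put
\[
\phi_t(x,u)=\int\varphi(\xi,s,\eta,r)\,e^{i(\ip x\xi+\ip u\mu-T\Psi)}\,d\xi\,ds\,d\eta.
\]
By Plancherel's theorem, $\|\phi_t\|_2\le T^C$. By \eqref{eq5.1},
\[
\frac1T\int_{I_T}\ip{p_{1+it}}{\phi_t}\,dt\longrightarrow\int a(\xi,s,r\eta)\,\overline\varphi\;d\xi\,ds\,d\eta\,dr>0.
\]
Indeed, if $\tau_{n'}\not\equiv\tau$, then $\tau_{n'}(s)\ne\tau(s)$ for almost every $s$, and the corresponding integral in $r$ tends to zero.

Write the $\cN$-component of $u$ as $T^2v$. Then $\int e^{itE}\phi_t\,dt$ is $T$ times an integral over $y=(\xi,s,\eta,r)$ with amplitude $\varphi$ and phase
\[
T^2\ip v{\gamma(s)}-T\Psi+T\ip v\eta+(\text{a linear function of }\xi,s,r).
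\]
Integration by parts in $\eta$ shows that it is negligible unless $v$ is near $\nabla_\eta\Psi(y_0)=\delta^2v_0$. For such $v$, the Hessian of $\ip v{\gamma(s)}$ represents a second fundamental form of $S$ at $s+\gamma(s)$, so it has constant rank $\rho$ by maximality. By Lemma~\ref{Lem5.2}, we can apply Lemma~\ref{Lem5.1} with $B=CT^{1-\rho-\rho'/2}$. It yields $2\varsigma(\cL)\ge2\rho+\rho'-1$, and \eqref{eq5.2} completes the proof.
\end{proof}

\section{Schr\"odinger kernels with two frequencies}\label{Sec6}
In this section the group is $G_0$, the operator is $\cL^\alpha$, and $(\alpha_1,\alpha_2)=(1,\alpha)$. Constants may depend on $\alpha$. We use the coordinates $(x_1,x_2,u)$ with $u\in\so(5)$, and $b_1\ge b_2$ refer to the $5\times5$ matrix $\mu$ dual to $u$. In the notation of Section~\ref{Sec1}, $W=\{\mu\oplus\alpha\mu\}$. Thus
\begin{equation}\label{eq6.1}
E_T(\mu)\subset C\{|x_i|\le T,\ |u|\le T^2,\ |\mu x_i|\le1,\ |\mu u|\le T\}.
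\end{equation}
The function $p_z^\mu(x)$ is the product of the kernels \eqref{eq2.1} on $\R^5$, taken at the times $\alpha_iz$ and the points $x_i$. In particular, $p_z$ is invariant under the action $(Ox_1,Ox_2,OuO^T)$ of $SO(5)$.

\subsection{The upper bound}
\begin{proposition}\label{Prop6.1}
For $T=|t|\ge2$ one has $\|k_t\|_1^2\lessapprox T^{21}M_\alpha(T)$.
\end{proposition}
\begin{proof}
Decompose dyadically in $|\mu|\asymp b_1$ and then in $|\mu\wedge\mu|/|\mu|\asymp b_2$, stopping at size $1/T$. This gives $O((\log T)^2)$ rotation-invariant $T$-cutoffs $w$. On the support of each,
\[
b_1+1/T\asymp1/M,\qquad b_2+1/T\asymp1/M',\qquad1\le M\le M'\le T.
\]
In polar coordinates, Lebesgue measure on $\so(5)$ has density $cb_1^2b_2^2(b_1^2-b_2^2)^2$. Hence \eqref{eq2.3} gives $\|w(D)k_t\|_2^2\le CM^{-7}M'^{-3}$.

Write $\mu=b_1\Pi+\mu'$, where $\Pi$ is the wedge product of an orthonormal pair and $\mu'$ vanishes on the plane of $\Pi$. Cover the six-dimensional manifold of all $\Pi$ by $O((T/M)^6)$ caps of radius $M/T$. Fix a cap with center $\Pi_0$, and let $P_1$ project onto the plane of $\Pi_0$. By \eqref{eq6.1}, the sets $E_T(\mu)$ belonging to this cap are covered by $O((T/M')^2)$ boxes
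\[
C\{|P_1x_i|\le M,\ |P_2x_i|\le M',\ |x_i|\le T,\ |P_1u|\le TM,\ |P_2u|\le TM'\},
\]
where $P_2$ runs over an $M'/T$-net of projections onto planes orthogonal to the first. Each box has volume $O((M^2M'^2T)^2(TM)^7(TM')^3)$. The total volume over all caps is $O(T^{20}M^5M'^5)$. Proposition~\ref{Prop2.2} gives
\begin{equation}\label{eq6.2}
\|w(D)k_t\|_1^2\lessapprox T^{20}(M'/M)^2.
\end{equation}
This suffices if $M'\le CM$. Otherwise $b_1\asymp1/M$ and $b_2\le b_1/2$ on $\supp w$, and we show that only part of each box is occupied.

Multiply $w$ by a smooth partition of unity in $\Pi$ adapted to the caps. Each piece $w_0$ is a $T$-cutoff. With $b=b_1$, its derivatives $(b\partial_b)^jw_0$ at fixed $\Pi,\mu'$ are bounded. The Laguerre expansion in the plane of $\Pi$ reads
\[
k_t^\mu(x)=\frac{b^2}{4\pi^2}\sum_{n\in\mathbb N_0^2}e^{-itm_nb}R(m_nb)\prod_{i=1}^2\ell_{n_i}\bigl(\tfrac b2|\Pi x_i|^2\bigr),\qquad m_n=\sum_i\alpha_i(2n_i+1).
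\]
Here $\ell_k(r)=e^{-r/2}L_k(r)$, and $R(c)$ is the kernel of $\chi(c+\cL')e^{-it\cL'}$, where $\cL'$ is the reduced operator in the other six variables. By \eqref{eq2.3}, all derivatives of $R$ are bounded. Only terms with $|n|\le CM$ are nonzero. We also have $|\ell_k|\le1$ and
\[
2r\ell_k'(r)=(k+1)\ell_{k+1}(r)-\ell_k(r)-k\ell_{k-1}(r).
\]
Apart from the exponential, each $b$-derivative thus costs $O(M^2)$. Integrating by parts in $b$ in the Fourier inversion formula, we find that $w_0(D)k_t(x,u)$ is negligible unless $|\ip u\Pi-tm_n|\le T^\epsilon M^2$ for some such $n$ and some $\Pi$ in the cap. On the boxes enlarged by $T^\epsilon$,
\[
|\ip u{\Pi-\Pi_0}|\le C\bigl(|P_1u|M/T+|u|M^2/T^2\bigr)\le CT^\epsilon M^2.
\]
The coordinate $\ip u{\Pi_0}$, which ranged over an interval of length about $TM$, is therefore confined to the $CT^\epsilon M^2$-neighborhood of $\{tm_n:|n|\le CM\}$.

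This neighborhood has measure $O(T^\epsilon M^4)$. Moreover, if $q\ge1$ is an integer and $\delta=\dist(q\alpha,\Z)$, each $m_n$ lies within $CM\delta/q$ of one of $O(qM)$ points of $q^{-1}\Z$. The measure is thus also $O(T^\epsilon(qM^3+TM^2\delta))$. We conclude that \eqref{eq6.2} improves to
\[
\|w(D)k_t\|_1^2\lessapprox\frac{T^{22}}{M^2}\cdot\frac{\min\{M^4,qM^3+TM^2\delta\}}{TM}=T^{21}\min\Bigl\{M,q+\frac{T\delta}M\Bigr\}\le T^{21}\bigl(q+\sqrt{T\delta}\bigr).
\]
It remains to minimize over $q$.
\end{proof}

\subsection{Test functions}
\begin{proposition}\label{Prop6.2}
For large $T$ there is a measurable family $\phi_t^\alpha$, $t\in I_T$, with
\[
\ip{p_{1+it}}{\phi_t^\alpha}=1,\qquad\|\phi_t^\alpha\|_2\le T^C,\qquad\|\phi_t^\alpha\|_\infty\lessapprox\bigl(T^{21}M_\alpha(T)\bigr)^{-1/2}.
\]
For $\alpha=1$ one also has $\sup_g\int_{I_T}|\phi_t^1(g)|\,dt\lessapprox T^{-21/2}$.
\end{proposition}
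\begin{proof}
Suppose first that $\alpha$ is irrational, and put $M=M_\alpha(T)/2$ and $h=M/t$. Then $M\to\infty$, and $M\le T^{1/3}$ by Dirichlet's theorem. By the definition of $M_\alpha$,
\begin{equation}\label{eq6.3}
\dist(q\alpha,\Z)\ge M^2/T,\qquad1\le q\le M.
\end{equation}

\emph{Step 1: The kernel over one cap.} Split $\R^5=\R^2\oplus\R^3$, and let $J$ be the rotation of $\R^2$ by a right angle. Write
\[
x_i=(My_i,t\zeta_i),\qquad\mu=\begin{pmatrix}\beta J/M&JY/t\\Y^TJ/t&\eta/t\end{pmatrix},\qquad u=\begin{pmatrix}u_1J&u_2\\-u_2^T&u_3\end{pmatrix}.
\]
Here $y,\zeta,Y$ are bounded, $\beta$ is near $1$, and $\eta\in\so(3)$ is small. By the implicit function theorem there is a rotation
\[
O=\exp\begin{pmatrix}0&hY'\\-hY'^T&0\end{pmatrix},\qquad Y'=Y/\beta+O(h),
\]
depending smoothly on $(\beta,Y,\eta,h)$, such that $O\mu O^T=bJ\oplus\eta'/t$. Expanding to second order gives
\begin{gather*}
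Mb=\beta+O(h^2),\qquad\eta'=\eta-hY^TJY/\beta+O(h^2),\\
Ox_i=\bigl(M(y_i+Y\zeta_i/\beta+O(h)),\ t(\zeta_i+O(h^2))\bigr).
\end{gather*}
Put $\theta_i=\alpha_it\beta/M$, so that $\alpha_i(1+it)b=i\theta_i+\alpha_i\beta/M+O(h)$. We regard $\theta$ as a further variable in the torus $(\R/2\pi\Z)^2$. Note that $Mh=th^2\le1$. For $\theta$ near $(\pi/4,\pi/4)$, formula \eqref{eq2.1} gives
\begin{equation}\label{eq6.4}
p_{1+it}^\mu(x)=M^{-2}t^{-3}\,a\,e^{it\psi+iM\Xi}.
\end{equation}
Here $|a|\asymp1$, all derivatives of $a$ in $(y,\zeta,\beta,Y,\eta,\theta)$ are bounded, and
\begin{gather*}
\psi=\frac14\sum_i\ip{H\cot(\alpha_iH)\zeta_i}{\zeta_i},\qquad H=i\eta,\qquad v=-\nabla_\eta\psi,\\
\Xi=\frac1{4\beta}\sum_i\cot\theta_i\,|\beta y_i+Y\zeta_i|^2+\frac1\beta\ip v{Y^TJY}.
\end{gather*}

We choose a base point. Let $\zeta_i=e_i$, where $e_1,e_2,e_3$ is the standard basis of $\R^3$. The quadratic part of $\psi$ is $-\frac1{12}\sum_i\alpha_i|\eta e_i|^2$, which is negative definite. So there is a small $\eta$ at which $\nabla_\eta^2\psi$ is nondegenerate and $v$ equals $v_0=c(e_1+e_2)\wedge e_3$, with $c\ne0$. Then
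\[
\ip{v_0}{Y^TJY}=c\ip{J(Ye_1+Ye_2)}{Ye_3}.
\]
The vector $Ye_3$ acts as a Lagrange multiplier for the constraint $Ye_1+Ye_2=0$. Hence $\Xi$ has a nondegenerate critical point in $Y$, with critical value
\[
\frac{\beta|y_1+y_2|^2}{4(\tan\theta_1+\tan\theta_2)}.
\]
Fix $y$ with $y_1+y_2\ne0$. This function of $(\beta,\theta)$ has nondegenerate Hessian at $(1,\pi/4,\pi/4)$, because the level curve of $\tan\theta_1+\tan\theta_2$ has nonzero curvature there. Taking the critical $Y$, we obtain a base point at which the Hessian of $\Xi$ in the nine variables $(\beta,Y,\theta)$ is nondegenerate.

\emph{Step 2: Testing over the cap.} Let $\varphi\ge0$ be a bump function of $(y,\zeta,\beta,Y,\eta,\theta)$ supported near the base point. With $\theta_i=\alpha_it\beta/M$ substituted, put
\[
f_t(x,u)=M^2t^3\int\varphi\,p_{1+it}^\mu(x)\,e^{i\ip\mu u}\,d\beta\,dY\,d\eta.
\]
As $t/M\to\infty$, the point $\theta$ becomes equidistributed in the torus when $\beta$ runs over any interval. Since $dx=M^4t^6\,dy\,d\zeta$, formula \eqref{eq6.4} gives
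\begin{equation}\label{eq6.5}
\ip{p_{1+it}}{f_t}\asymp M^2T^3.
\end{equation}
Fourier expansion in $\theta$ yields $f_t=\sum_{n\in\Z^2}f_{t,n}$, where
\[
f_{t,n}=\frac1{4\pi^2}\int\varphi a\,e^{i(t\psi+M\Xi-n\cdot\theta+(n_1+\alpha n_2)t\beta/M+\ip\mu u)}\,d\theta\,d\beta\,dY\,d\eta.
\]
Integrate by parts in each of $\theta,\beta,Y,\eta$. Up to a negligible total error, we need only the terms with
\begin{equation}\label{eq6.6}
|n|\le T^\epsilon M,\quad|u_1+t(n_1+\alpha n_2)|\le T^\epsilon M^2,\quad|u_2|\le T^{1+\epsilon}M,\quad u_3/t^2\text{ near }v_0.
\end{equation}
By \eqref{eq6.3}, the numbers $n_1+\alpha n_2$ with $n_2$ in an interval of length $M$ are $M^2/T$-separated. At each point, $O(T^{2\epsilon})$ terms therefore remain.

For these terms, apply stationary phase in $\eta$, with large parameter $t$ and phase $\psi+\ip\eta{u_3/t^2}+h\Xi$. This gives the factor $t^{-3/2}$. Let $\eta_c$ be the critical point for $h=0$; it does not depend on $(\beta,Y,\theta)$. Up to affine terms, the remaining phase in these variables is $M\Xi|_{\eta=\eta_c}+O(th^2)$. A second application gives $|f_{t,n}|\le Ct^{-3/2}M^{-9/2}$. Thus, for every $N$,
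\begin{equation}\label{eq6.7}
|f_t|\le CT^{3\epsilon}T^{-3/2}M^{-9/2}\mathbf 1_{\mathcal R}+O(T^{-N}).
\end{equation}
Here $\mathcal R$ is the set where the $\R^2$-components of the $x_i$ are $O(M)$, where $|u_1|+|u_2|\le CT^{1+\epsilon}M$, and where $(\zeta_1,\zeta_2,u_3/t^2)$ is near $(e_1,e_2,v_0)$ for some $t\in I_T$.

If $\alpha$ is rational, then $M_\alpha$ is bounded, and we take $M=1$. The real part of $\alpha_i(1+it)b$ is now bounded below. Hence \eqref{eq6.4} holds for all $\theta$ with $\Xi=0$, and we take $\varphi$ independent of $\theta$. The same argument, with stationary phase in $\eta$ only, proves \eqref{eq6.5}--\eqref{eq6.7}. In this case $a$ is $e^{-i\theta_1-i\theta_2}$ times a power series in $e^{-2i\theta_1},e^{-2i\theta_2}$, so only terms with $n_1,n_2<0$ occur. For $\alpha=1$ and a fixed point $(x,u)$, condition \eqref{eq6.6} then confines $t$ to a set of measure $O(T^\epsilon)$ for each $n$. So $\int_{I_T}|f_t|\,dt$ also satisfies \eqref{eq6.7}.

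\emph{Step 3: Averaging over rotations.} Put
\[
\phi_t^\alpha(g)=\ip{p_{1+it}}{f_t}^{-1}\int_{SO(5)}f_t(Og)\,dO.
\]
Invariance gives $\ip{p_{1+it}}{\phi_t^\alpha}=1$, and Plancherel's theorem gives the $L^2$ bound. Suppose that $g$ and $Og$ both lie in $\mathcal R$, and let $e=(e',e'')$ be a unit vector in $O^T\R^2$. Then $|\ip{x_i}e|\le CM$ and $|ue|\le CT^{1+\epsilon}M$. It follows that
\[
|\ip{\zeta_1}{e''}|+|\ip{\zeta_2}{e''}|+|t^{-2}u_3e''|\le CT^\epsilon M/T.
\]
Since $v_0e_3\ne0$, we get $|e''|\le CT^\epsilon M/T$. For every $g$, the set $\{O:Og\in\mathcal R\}$ therefore has measure $O((T^\epsilon M/T)^6)$. By \eqref{eq6.5} and \eqref{eq6.7},
\[
\|\phi_t^\alpha\|_\infty\lessapprox M^{-2}T^{-3}\cdot T^{-3/2}M^{-9/2}\cdot(M/T)^6=T^{-21/2}M^{-1/2}.
\]
For $\alpha=1$ the same computation bounds the integral over $t$.
\end{proof}

\section{The multiplier theorems and sharpness}\label{Sec7}
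We use the following standard reduction. Suppose that $\|K_F\|_1\le C_s\|F\|_{H^s}$ for all $s>s_0$ and all $F$ supported in $[1/2,2]$. Then the weak type $(1,1)$ and $L^p$ bounds by $\|F\|_{H^s,\mathrm{sloc}}$ hold for all $s>s_0$ and $1<p<\infty$. Indeed, interpolation with the weighted estimates of \cite{MauMed} inserts a small power of the homogeneous norm in the $L^1$ bound, and Calder\'on--Zygmund theory applies. See \cite[Theorem 4.6]{Mar}, or the argument in \cite[Section 6]{HY}.

\begin{proof}[Proof of Theorem~\ref{Thm1.2}]
The multiplier bounds follow from Proposition~\ref{Prop4.2}, and the lower bound is Proposition~\ref{Prop5.3}. If $e(G)=0$, the upper bound and the inequality $\varsigma(\cL)\ge d/2$ of \cite{MMtop} give $\varsigma(\cL)=d/2$. If $e(G)>0$, apply Proposition~\ref{Prop5.3} to the stratum in Lemma~\ref{Lem3.2}. This gives $2\varsigma(\cL)\ge d+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1.1}]
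By Proposition~\ref{Prop3.3}, $G$ is regular. By \eqref{eq3.3} and \eqref{eq3.4}, a nonzero stratum has $e(S)\le0$ if $k\le1$, and
\[
e(S)=\min\bigl\{d_2-d_1-\tbinom{k-1}2,\ (k-1)(d_1-k)\bigr\}\qquad\text{if }k\ge2.
\]
Since $k\equiv d_1$ modulo $2$, none of these numbers is positive when $d_2\le2\lceil d_1/2\rceil$. Otherwise the stratum with $k\in\{2,3\}$ in Proposition~\ref{Prop3.3} has $e(S)>0$. Part (i) now follows from Theorem~\ref{Thm1.2}. Under \eqref{eq1.1} the strata with $k\ge2$ have no defect. The upper and lower bounds in Theorem~\ref{Thm1.2} then agree, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm1.3}]
Let $\vartheta$ be the upper limit in \eqref{eq1.3}, and let $\chi=1$ on $[0,2]$. If $\supp F\subset[1/2,2]$, then $K_F$ is the integral, against $\widehat F(-t)\,dt/2\pi$, of the tensor product of the kernels $k_t$ of the three factors. Since $M_1(T)=1$, Proposition~\ref{Prop6.1} gives
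\[
\|K_F\|_1\le C_\epsilon\int|\widehat F(t)|(1+|t|)^{(63+\vartheta)/2+\epsilon}\,dt\le C_\epsilon\|F\|_{H^{32+\vartheta/2+2\epsilon}}.
\]
Conversely, apply Lemma~\ref{Lem5.1} to $\phi_t^\alpha\otimes\phi_t^{\alpha'}\otimes\phi_t^1$. We use the supremum bounds of Proposition~\ref{Prop6.2} for the first two factors and the integral bound for the third. For $s>\varsigma(\cL_{\alpha,\alpha'})$ we obtain
\[
1\lessapprox T^{s-1/2}\bigl(T^{63}M_\alpha(T)M_{\alpha'}(T)\bigr)^{-1/2}.
\]
This proves \eqref{eq1.3}.

It remains to evaluate $\vartheta$. For rational $\alpha$, the function $M_\alpha$ is bounded. For irrational $\alpha$, let $q_k$ be the denominators of its convergents. These are the best approximations, and $\dist(q_k\alpha,\Z)\asymp1/q_{k+1}$; see \cite{Khi}. Hence $M_\alpha(T)\asymp\min_k(q_k+\sqrt{T/q_{k+1}})$, that is,
\begin{equation}\label{eq7.1}
M_\alpha(T)\asymp\max\bigl\{q_k,\sqrt{T/q_{k+1}}\bigr\}\qquad\text{for }q_k^3\le T\le q_{k+1}^3.
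\end{equation}
The right side is at most $T^{1/3}$, with equality at $T=q_k^3$. So $\vartheta=0$ if both numbers are rational, and $\vartheta=1/3$ if exactly one of them is.

Fix $0<\gamma\le1$ and put $R_k=2^{k!}$. Any two finite continued fractions can be continued so that, with finitely many exceptions, the denominators of $\alpha$ are comparable to the successive $R_k$, and those of $\alpha'$ to the successive $R_k^\gamma$. Such pairs are dense. Put $f(y)=y^{-1}\min\{1,(y-1)_+/2\}$. By \eqref{eq7.1}, uniformly for $T=R_k^y\in[R_k^\gamma,R_{k+1}^\gamma]$,
\[
\frac{\log M_\alpha(T)}{\log T}=f(y)+o(1),\qquad\frac{\log M_{\alpha'}(T)}{\log T}=f(y/\gamma)+o(1)\qquad(k\to\infty).
\]
Therefore $\vartheta=\max_{y>0}(f(y)+f(y/\gamma))$. This is a continuous function of $\gamma$. It equals $2/3$ at $\gamma=1$ and lies between $1/3$ and $1/3+\gamma$. It thus takes every value in $(1/3,2/3]$, which completes the proof.
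\end{proof}

\end{document}
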